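\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\SH}{\mathrm{SH}}

\begin{document}

\title[Gromov-Witten theory and modular forms]{Gromov-Witten theory and modular forms\\ for holomorphic-symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

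\begin{abstract}
We prove modularity in reduced Gromov--Witten theory for every deformation type of holomorphic-symplectic varieties with $b_2\geq 5$. For curve classes of degree one over the base of a Lagrangian fibration, all genus $0$ descendent series with insertions generated by $H^2$ are quasi-modular forms. They are governed by $n$ series, where $2n$ is the dimension. We write these as theta series divided by an eta product and prove a holomorphic anomaly equation which depends only on $n$. No assumption is made on the singular fibers. As an application, the exponential growth rate of the virtual classes of uniruled divisors is determined by the second Chern class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{K3 surfaces}
Let $N_d$ be the reduced genus $0$ Gromov--Witten invariant of a K3 surface in a primitive class of square $2d$. The formula of Yau and Zaslow \cite{YZ}, proven in this form by Bryan and Leung \cite{BL}, reads
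\[ \sum_{d} N_d\, q^d = \frac{1}{\eta(q)^{24}}, \qquad \eta(q)=q^{1/24}\prod_{i\geq 1}(1-q^i). \]
The series is a modular form of weight $-12=-1-b_2/2$, and $\log N_d\sim 4\pi\sqrt d$.

In higher dimension, Oberdieck computed the corresponding invariants in $K3^{[n]}$-type \cite{Ob1}. He proved modularity and a holomorphic anomaly equation in genus $0$ with at most three markings \cite{Ob3}. For fourfolds see also \cite{COT}. These results use the Hilbert scheme as a model. In \cite{Ob2} he conjectured a multiple cover formula in $K3^{[n]}$-type, and he expected the other deformation types to behave similarly, while noting the lack of evidence. In this paper we show that modularity is a property of holomorphic-symplectic varieties in general.

\subsection{Holomorphic-symplectic varieties}
Let $X$ be a projective irreducible holomorphic-symplectic variety of dimension $2n\geq 4$ with $b_2=b_2(X)\geq 5$. We identify $H_2(X,\BQ)$ with $H^2(X,\BQ)$ by the Beauville--Bogomolov--Fujiki form $(-,-)$. Let
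\[ \pi: X\to \p^n, \qquad f=\pi^*c_1(\CO(1)), \]
be a Lagrangian fibration, and let $\beta\in H_2(X,\BZ)$ be a Hodge class with
\[ \beta\cdot f=1. \]

Every deformation type with $b_2\geq 5$ contains such triples $(X,\pi,\beta)$. Indeed, the lattice has an isotropic vector, so a Lagrangian fibration exists on a deformation by the recent proofs of the SYZ conjecture \cite{EM,OAI1}. Its base is $\p^n$ \cite{OAI2} and $f$ is primitive \cite{KV1,KV2}. A small deformation then makes some class of degree one algebraic. We use these results only for this remark. In the four known deformation types, Eichler's criterion shows that every primitive curve class of positive square is deformation equivalent to some $\beta$ as above.

Let $F$ be the positive generator of $H_2(X,\BZ)\cap \BQ f$, and set
\[ \beta_d=\beta+dF, \qquad h=\beta-\tfrac12(\beta,\beta)f. \]
Then $(h,h)=0$, $(h,f)=1$ and $\beta_d\cdot h=\frac12(\beta_d,\beta_d)$. Let $\SH(X)\subset H^*(X,\BQ)$ be the subring generated by $H^2(X,\BQ)$. Its relations are generated by $x^{n+1}=0$ for isotropic $x$ \cite{Ve1}. Hence it has a multiplicative grading with
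\[ \wt(f)=0,\qquad \wt(h)=2,\qquad \wt(x)=1 \ \text{ for } x\perp f,h. \]

By a \emph{quasi-modular form} we mean a polynomial in
\[ G_2(q)=-\frac1{24}+\sum_{i\geq1}\sum_{d|i}d\,q^i \]
whose coefficients are weakly holomorphic modular forms, of integral or half-integral weight, for a congruence subgroup. We write $\langle\ \cdot\ \rangle_\beta$ for reduced genus $0$ Gromov--Witten invariants.

\begin{thm}\label{thm:main}
For all homogeneous $\gamma_1,\dots,\gamma_r\in \SH(X)$ and all $a_i\geq 0$, the series
\[ \sum_{d\in\BZ}\big\langle \tau_{a_1}(\gamma_1)\cdots\tau_{a_r}(\gamma_r)\big\rangle_{\beta_d}\, q^{\frac12(\beta_d,\beta_d)} \]
is a quasi-modular form of weight $1-\frac{b_2}{2}-2n+\sum_i \wt(\gamma_i)$.
\end{thm}

\subsection{The formula}
All series in Theorem~\ref{thm:main} are expressed through $n$ of them. Consider the denominators of the diagonal Pad\'e approximants of $e^u$,
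\[ P_m(u)=\sum_{i=0}^m(-1)^{m-i}\frac{(2m-i)!}{i!\,(m-i)!}\,u^i. \]

\begin{prop}\label{prop:pade}
For every non-zero Hodge class $\beta\in H_2(X,\BZ)$ there are numbers $N_1(\beta),\dots,N_n(\beta)\in \BQ$ such that for all $x\in H^2(X,\BQ)$,
\[ \sum_{a\geq 0}\big\langle\tau_a(e^x)\big\rangle_\beta=\sum_{m=1}^n N_m(\beta)\,P_m(\beta\cdot x)\,\frac{\big(\frac12(x,x)\big)^{n-m}}{(n-m)!}. \]
\end{prop}

Define the constants $c_X$ and $r_X$ by the formula of Nieper-Wi\ss kirchen \cite{NW},
\begin{equation}\label{eq:rX}
\int_X e^x\sqrt{\mathrm{td}_X}=\frac{c_X}{n!}\Big(r_X+\tfrac12(x,x)\Big)^n.
\end{equation}
By Proposition~\ref{prop:pade} the virtual class of uniruled divisors is
\[ \ev_*[\Mbar_{0,1}(X,\beta)]^{\mathrm{red}}=c_X^{-1}N_1(\beta)\,\beta\ \in H^2(X,\BQ). \]
We form the generating series
\[ \sN_m(q)=\sum_{d\in \BZ} N_m(\beta_d)\,q^{\frac12(\beta_d,\beta_d)}. \]

By deformation invariance we may take $(X,\pi,\beta)$ very general. Let $\ell\subset\p^n$ be a general line. The singular fibers of $X_\ell=\pi^{-1}(\ell)\to \ell$ have Kodaira type I, II, III or IV in the sense of Hwang and Oguiso, see Section~\ref{subsec:fibers}. All rational curves in the $j$-th singular fiber have the same degree $k_j\in\BQ_{>0}$ against $h$. According to the type of the fiber we put
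\begin{equation}\label{eq:etaj}
\eta_j=\ \eta(q^{k_j}),\quad \eta(q^{k_j})^2,\quad \eta(q^{k_j})\eta(q^{2k_j}),\quad \eta(q^{k_j})\eta(q^{3k_j}).
\end{equation}
Let $\sS$ be the set of sections of $X_\ell\to\ell$. We will show that it is non-empty. It is a torsor under the Mordell--Weil group $\Lambda$, which carries the N\'eron--Tate form $|\cdot|^2$ defined by $h$. We write $\sS_\BQ$ for the associated affine space over $\Lambda_\BQ$.

\begin{thm}\label{thm:formula}
There exist a point $c\in \sS_\BQ$ and homogeneous polynomials $p_k$ of degree $2k$ on $\Lambda_\BQ$, with $p_0=1$, such that
\begin{equation}\label{eq:formula}
\sN_m(q)=\frac{1}{n!\,\prod_j\eta_j}\ \sum_{s\in\sS}p_{n-m}(s-c)\,q^{\frac12|s-c|^2}.
\end{equation}
The series $\sN_m$ is a non-zero quasi-modular form of weight $1-\frac{b_2}2-2m$ with non-negative coefficients. It satisfies the holomorphic anomaly equation
\begin{equation}\label{eq:HAE}
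\frac{d}{dG_2}\sN_m=-2(m+1)(n-m)\,\sN_{m+1}.
\end{equation}
\end{thm}

In particular, $\sN_n$ is modular, and the series $\sN_1$ of uniruled divisors determines every series in Theorem~\ref{thm:main}. Its weight is $-1-b_2/2$, as for K3 surfaces. In $K3^{[2]}$-type we have $N_1=G$ and $N_2=2F$ in the notation of \cite[Sec.~2.5]{Ob2}, and \eqref{eq:HAE} agrees with the evaluations recalled there.

\begin{cor}\label{cor:growth}
We have
\[ \limsup_{d\to\infty}\ \frac{\log N_1(\beta_d)}{\sqrt{\frac12(\beta_d,\beta_d)}}=4\pi\sqrt{r_X}. \]
\end{cor}

In Section~\ref{subsec:examples} we evaluate all $\sN_m$ in closed form in $K3^{[n]}$-type and in generalized Kummer type.

\subsection{Method and related work}
We compute $N_m$ by counting the rational curves that meet a general fiber of $\pi$. As in \cite{BL}, such a curve consists of a section over a line and of components in singular fibers. The sections give the theta series and the other components give the eta product. Two further identities are needed. The first shows that the smallest value of the degree on $\sS_\BQ$ matches the leading exponent of the eta product (Proposition~\ref{prop:degree}). The second computes the Laplacian of $p_k$ and yields the anomaly equation (Proposition~\ref{prop:laplace}).

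Our reconstruction step uses the divisor relations of Lee and Pandharipande \cite{LP}. The local counts follow the deformation method of Bryan, Katz and Leung \cite{BKL}. The cohomology of a very general Lagrangian fibration over a line has recently been used to bound $b_2$, see \cite{FWZ,B2}. The restriction to types I--IV appears in \cite{KOS}, and a stronger form of Lemma~\ref{lemma:simple} is due to Varvak \cite{Va}. The calculation of $c_2$ in Section~\ref{subsec:growth} follows Sawon's formula for the degree of the discriminant \cite{Sa}.

Our results do not cover insertions outside $\SH(X)$ or classes of higher degree over $\p^n$. In particular, we do not address the multiple cover conjecture of \cite{Ob2}.

\subsection{Convention}
We work over $\BC$. General points and lines are chosen outside a countable union of proper closed subsets. A subvariety is \emph{vertical} if it does not dominate the base. Invariants in non-effective classes are zero.

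\section{Reconstruction}

\subsection{Overview}
We prove Proposition~\ref{prop:pade} and reduce Theorem~\ref{thm:main} to Theorem~\ref{thm:formula}.

The class $[\Mbar_{0,r}(X,\beta)]^{\mathrm{red}}$ has dimension $2n-2+r$. It is invariant under deformations that keep $\beta$ of Hodge type. Its restriction to a boundary divisor vanishes if both sides have non-zero degree. Otherwise the restriction is the product of a reduced class and the ordinary class in degree $0$. We refer to \cite{MP,MPT,Ob1}.

By \cite{LP}, for $i\neq j$ and $x\in H^2(X,\BQ)$ we have
\begin{equation}\label{eq:LP}
\begin{aligned}
\ev_i^*x&=\ev_j^*x+(\beta\cdot x)\psi_j-\sum_{\beta'+\beta''=\beta}(\beta'\cdot x)D_{i,\beta'|j,\beta''},\\
\psi_i+\psi_j&=\sum_{\beta'+\beta''=\beta}D_{i,\beta'|j,\beta''}.
\end{aligned}
\end{equation}
Here $D_{i,\beta'|j,\beta''}$ is the boundary divisor which separates the two markings with the given degrees. These are relations on families of genus $0$ curves, so they hold against the reduced class.

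\subsection{One-point invariants}
\begin{proof}[Proof of Proposition~\ref{prop:pade}]
Let $\Phi(x)$ be the left hand side, a polynomial of degree less than $2n$. Put $u=\beta\cdot x$ and $Q=\frac12(x,x)$.

The classes $\ev_*(\psi^a\cap[\Mbar_{0,1}(X,\beta)]^{\mathrm{red}})$ are of Hodge type for all nearby periods $\sigma\perp\beta$. Hence they are annihilated by the corresponding elements $\sigma\wedge\bar\sigma\in\mathfrak{so}(H^2(X,\BC))$. These elements span $\bigwedge^2\beta^\perp$, which is the stabilizer of $\beta$. It follows that $\Phi$ is a polynomial in $u$ and $Q$.

If $\xi$ is isotropic, then $\xi^{n+1}=0$, so $\Phi(x+t\xi)$ has degree at most $n$ in $t$. On such lines $u$ and $Q$ are linear in $t$ with independent slopes. Therefore
\[ \Phi=\sum_{m=0}^n\phi_m(u)\,Q^{n-m},\qquad \deg \phi_m\leq m. \]
We have $\phi_0=0$ because $\deg\Phi<2n$.

On $\Mbar_{0,2}(X,\beta)$ the boundary terms in \eqref{eq:LP} have non-zero degree on both sides, by stability. With $x_i=\ev_i^*x$ we obtain $x_2=x_1+u\psi_1$ and $\psi_1=-\psi_2$ against the reduced class. By the string equation, the part of $\Phi$ of degree $i\leq 2n$ is $\frac1{i!}\int x_1^i\psi_1^{2n-i}$. The part of $e^u\Phi$ of degree $i$ is thus
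\[ \frac1{i!}\int(x_1+u\psi_1)^i\psi_1^{2n-i}=\frac{(-1)^i}{i!}\int x_2^i\psi_2^{2n-i}. \]
Hence $e^u\Phi(x)$ and $\Phi(-x)$ agree up to degree $2n$, that is,
\[ e^u\phi_m(u)=\phi_m(-u)+O(u^{2m+1}). \]
By the uniqueness of the Pad\'e approximant, $\phi_m$ is a multiple of $P_m$.
\end{proof}

Take $x=sf+th$ and extract the coefficient of $s^nt^{n-m}$. Since $P_m$ is monic of degree $m$, we find
\begin{equation}\label{eq:Nm}
N_m(\beta_d)=\frac1{n!}\big\langle\tau_{m-1}(f^nh^{n-m})\big\rangle_{\beta_d}.
\end{equation}

\subsection{Several markings}
\begin{lemma}
Theorem~\ref{thm:formula} implies Theorem~\ref{thm:main}.
\end{lemma}
\begin{proof}
Let $x\in H^2(X,\BQ)$ be homogeneous. On generating series, multiplication by $\beta_d\cdot x$ is the identity for $x=f$, it is $q\frac{d}{dq}$ for $x=h$, and it is zero for $x\perp f,h$. In each case it preserves quasi-modularity and raises the weight by $\wt(x)$.

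By Proposition~\ref{prop:pade}, the invariant $\langle\tau_a(x_1\cdots x_i)\rangle_{\beta_d}$ is a universal linear combination of the following terms: $N_m(\beta_d)$, times $n-m$ pairings $(x_e,x_{e'})$, times $\beta_d\cdot x_e$ for each remaining index. A non-zero pairing has $\wt(x_e)+\wt(x_{e'})=2$. This proves the case $r=1$.

For $r\geq 2$, use \eqref{eq:LP} to move all divisors and $\psi$-classes from the last marking to the first. Then remove the last marking by the string equation. In each boundary term one side has degree $0$. Such a term is a multiple of an invariant with fewer markings, in which the insertions from that side are multiplied together at the node. All insertions stay in $\SH(X)$. Whenever a divisor $x$ is removed, a factor $\beta_d\cdot x$ appears. We conclude by induction on $r$.
\end{proof}

\section{The fibration over a line}

\subsection{Overview}
The fibration $\pi$ deforms along the Hodge locus of $f$ \cite{Ma2}. We replace $X$ by a very general small deformation on which $f$ and $\beta$ are of Hodge type. It is projective, its rational N\'eron--Severi group is spanned by $f$ and $h$, and $h$ is $\pi$-ample. Since $b_2\geq5$, the transcendental part
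\[ T=\{f,h\}^\perp\subset H^2(X,\BQ) \]
is a simple Hodge structure with endomorphism ring $\BQ$.

Let $U\subset\p^n$ be the complement of the discriminant, and let $V=R^1\pi_*\BQ|_U$. The image of $H^2(X,\BQ)$ in the cohomology of a smooth fiber is spanned by $h$. By the global invariant cycle theorem,
\begin{equation}\label{eq:inv}
\dim H^0(U,\textstyle\bigwedge^2V)=1.
\end{equation}
In this section we describe the singular fibers and the sections of $X_\ell\to\ell$.

\subsection{Singular fibers}\label{subsec:fibers}
The class of a vertical prime divisor of $X$ is a multiple of $f$. The multiple is an integer because $f$ is primitive, so the divisor is pulled back from $\p^n$. Hence the preimage of each component of the discriminant is reduced and irreducible.

For a general line $\ell$ the variety $X_\ell$ is smooth with reduced fibers. The symplectic form $\sigma$ turns its conormal bundle into a subbundle
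\[ \CF\cong\pi^*\CO_\ell(-1)^{\oplus (n-1)}\subset T_{X_\ell}. \]
Over a disc in $\ell$, the bundle $\CF$ is generated by commuting Hamiltonian vector fields. They define a locally free action of $\BC^{n-1}$ which preserves the fibers. We call its orbits \emph{leaves}. The local leaf spaces are symplectic surfaces.

Let $X_j$ be a singular fiber of $X_\ell$. Hwang and Oguiso prove the following \cite[Thm.~1.3, Thm.~1.4, Prop.~2.2--2.4]{HO}.
\begin{itemize}
\item The singular locus $Z_j\subset X_j$ is a finite union of compact leaves.
\item Each component of the normalization of $X_j$ is a $\p^1$-bundle over an abelian variety, with fibers transversal to the leaves. The images of these fibers are the \emph{characteristic curves}.
\item The group $\BC^{n-1}$ acts transitively on the maximal connected chains of characteristic curves, which are called \emph{characteristic cycles}.
\end{itemize}
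The characteristic curves are the only rational curves in $X_j$. By the irreducibility noted above, they all have the same degree $k_j>0$ against $h$.

Let $\Gamma_j$ be the universal cover of a characteristic cycle. It maps locally homeomorphically onto the fiber in the local leaf spaces. Gluing these spaces along $\Gamma_j$ gives a germ of a symplectic surface $\Sigma_j$ over a disc. We also write $\Gamma_j$ for its central fiber. This fiber is reduced and simply connected, with rational components. By adjunction there are four possibilities:
\[
\begin{array}{c|l|c}
\text{type}&\Gamma_j&m_j\\\hline
\mathrm{I}&\text{an infinite chain of $(-2)$-curves}&1\\
\mathrm{II}&\text{a cuspidal curve}&1\\
\mathrm{III}&\text{two tangent $(-2)$-curves}&2\\
\mathrm{IV}&\text{three concurrent $(-2)$-curves}&3
\end{array}
\]
Here $m_j$ is the number of components per singular point. In types II--IV, which we call \emph{additive}, $\Sigma_j$ is a minimal elliptic surface. In type I the Hamiltonian flow is periodic. It makes $\Sigma_j$ a germ of the toric surface with rays $(i,1)$, $i\in\BZ$, which covers the Tate curve.

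We need the following facts about the local monodromy $\gamma_j$ on $V$, see also \cite{FWZ}:
\begin{equation}\label{eq:mon}
\operatorname{rank}(\gamma_j-1)=\begin{cases}1&\text{in type I,}\\2&\text{otherwise,}\end{cases}
\qquad \det(\gamma_j+1)\neq0.
\end{equation}
For the first, the invariant periods are those of a component of $X_j\setminus Z_j$. This component is an extension of an abelian variety by $\BC^*$ or $\BC$ respectively. For the second, every eigenvalue other than $1$ occurs on the Milnor fiber of the transversal singularity. This singularity is $A_1$, $A_2$, $A_3$ or $D_4$, and for these plane curves $-1$ does not occur.

\subsection{The general fiber}
\begin{lemma}\label{lemma:simple}
The period map of $\pi$ is generically immersive, and the very general fiber $A$ is a simple abelian variety.
\end{lemma}
\begin{proof}
By Bakker's theorem \cite{Ba} the period map is constant or generically immersive. Suppose it is constant. Then the monodromy is finite and acts on $H^{1,0}(A)$. By \eqref{eq:inv} this representation is irreducible. By \eqref{eq:mon} each $\gamma_j$ acts as a complex reflection of order at least $3$, so the representation is not self-dual. The endomorphism ring of $V$ is therefore an imaginary quadratic field of Hodge type $(0,0)$. It acts on the Hodge structure $H^1(U,V)$ and on its transcendental part of weight $2$, which is $T$. This is a contradiction.

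Identify $H^{1,0}(A)$ with the tangent space of $\p^n$. The differential of the period map is a symmetric trilinear form $C$ \cite{DM}, and we have just shown that it has no kernel. Let $x\in\operatorname{End}(A)_\BQ$, with Rosati adjoint $x^\dagger$. Since $x$ extends to the nearby fibers,
\[ C(xu,v,w)=C(u,x^\dagger v,w)=C(u,v,xw)=C(x^\dagger u,v,w). \]
Hence $x=x^\dagger$ for all $x$, and $\operatorname{End}(A)_\BR\cong\BR^e$. Accordingly $H^1(A,\BR)$ splits into $e$ summands of even dimension, which the monodromy permutes.

The $\gamma_j$ generate the monodromy group. If $e>1$, then by \eqref{eq:inv} some $\gamma_j$ permutes $l\geq2$ of the summands cyclically. Its eigenvalues on their sum are invariant under multiplication by $l$-th roots of unity. At most two of them differ from $1$, so $l=2$ and $-1$ is an eigenvalue. This contradicts \eqref{eq:mon}.
\end{proof}

Fix a general point $o\in\p^n$ with fiber $A$, and let $\ell'$ be \emph{any} line through $o$. By the lemma, the abelian scheme over $\ell'\cap U$ has no constant part. By the theorem of the fixed part and semisimplicity,
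\begin{equation}\label{eq:nofixed}
H^0(\ell'\cap U,V)=0,\qquad H^2_c(\ell'\cap U,V)=0.
\end{equation}
By the Lang--N\'eron theorem its group of sections is finitely generated. In particular, sections of $\pi$ over $\ell'$ do not move.

\subsection{Sections}
Let $\ell$ be general and let $\iota:\ell\cap U\to\ell$ be the inclusion. The group $\sH=H^1(\ell,\iota_*V)$ is a subquotient of $H^2(X_\ell,\BQ)$. Its Hodge classes form $\Lambda_\BQ$ \cite{Zu}.

\begin{lemma}\label{lemma:rank}
We have $H^{2,0}(X_\ell)=\BC\sigma$ and $\sH=T\oplus\Lambda_\BQ$. Moreover,
\[ \operatorname{rank}\Lambda=\sum_j\operatorname{rank}(\gamma_j-1)-4n-b_2+2. \]
\end{lemma}
\begin{proof}
By \cite{Ma1} we have $R^i\pi_*\CO_X=\Omega^i_{\p^n}$. Hence
\[ H^2(X_\ell,\CO)=H^1(\ell,\Omega^1_{\p^n}|_\ell)=\BC. \]
The form $\sigma$ is non-zero on $X_\ell$ because $\dim X_\ell>n$. So $T$ embeds into $\sH$ with a complement of type $(1,1)$. The rank follows from the Euler characteristic of $\iota_*V$ and \eqref{eq:nofixed}.
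\end{proof}

\begin{lemma}
The fibration $X_\ell\to\ell$ has a section.
\end{lemma}
\begin{proof}
We first lift $\beta$ to $X_\ell$. Let $P\subset\p^n$ be the union of $U$ and the locus in the discriminant along which $\pi$ is topologically locally trivial. Its complement has codimension at least $2$, and $\pi$ is equidimensional. So passing to $P$ and $\pi^{-1}(P)$ does not change $H^1$ or $H^2$. Fix a prime $p$ and let $R^i=R^i\pi_*(\BZ/p)|_P$. We compare the Leray spectral sequences over $P$ and over $\ell$.

Since $X$ is simply connected and $f$ is primitive, $H^0(P,R^1)=0$. Since $\pi$ has local sections over $P$, the sheaf $R^1$ has no sections supported on the discriminant. The map $\pi_1(\ell\cap U)\to\pi_1(U)$ is surjective, and $\ell$ meets each component of the discriminant. Hence a section over $\ell$ of any $R^1$-torsor extends to $P$. This gives $H^0(\ell,R^1)=0$ and the injectivity of $H^1(P,R^1)\to H^1(\ell,R^1)$. Restriction to $\ell$ is also injective on $H^0(P,R^2)$ and on $H^2(P,\BZ/p)$.

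It follows that $H^1(X_\ell,\BZ/p)=0$ and that $H^2(X,\BZ/p)\to H^2(X_\ell,\BZ/p)$ is injective, for all $p$. Thus $H_2(X_\ell,\BZ)\to H_2(X,\BZ)$ is surjective.

A lift of $\beta$ is a Hodge class by Lemma~\ref{lemma:rank}. We lift it further to the Deligne cohomology group $H^{2n}_{\mathcal D}(X_\ell,\BZ(n))$. On a smooth fiber, a Deligne class of degree one is the class of a unique point. Restriction to fibers therefore defines a holomorphic section $s$ over $\ell\cap U$.

A multiple of our Hodge class is the class of an algebraic $1$-cycle. The two Deligne classes differ by an element of the intermediate Jacobian of $X_\ell$, which restricts to zero on the fibers by \eqref{eq:nofixed}. So a multiple of $s$ is algebraic. Then $s$ is a section of a finite cover of $\ell\cap U$. It is algebraic and extends over $\ell$.
\end{proof}

\section{The degree of a section}

\subsection{Overview}
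Let $\mu_j$ be the leading exponent of $\eta_j$. By \eqref{eq:etaj},
\begin{equation}\label{eq:muj}
\mu_j=\frac{k_j\kappa_j}{2m_j},\qquad \kappa_j=\tfrac1{12},\ \tfrac16,\ \tfrac12,\ 1\ \text{ in types I, II, III, IV.}
\end{equation}
In this section we prove the following.

\begin{prop}\label{prop:degree}
There is a unique $c\in\sS_\BQ$ such that for all $s\in\sS$,
\[ \deg s^*h=\tfrac12|s-c|^2-\sum_j\mu_j. \]
\end{prop}

\subsection{Vertical divisors}\label{subsec:vertical}
Let $\widetilde X\to X_\ell$ be a sequence of blow-ups along compact leaves in singular fibers. It induces blow-ups $\widetilde\Sigma_j\to\Sigma_j$. A vertical divisor on $\widetilde X$ is a union of leaves, so it has a trace on $\widetilde\Sigma_j$. We use two facts.
\begin{enumerate}
\item[(i)] A vertical divisor of degree zero on all vertical rational curves is a combination of fibers. In the additive types this is Zariski's lemma. In type I it holds because a bounded sequence with vanishing second differences is constant.
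\item[(ii)] The product of two vertical divisors is a combination of compact leaves, with multiplicities computed on $\widetilde\Sigma_j$. Here we eliminate self-intersections by using that a fiber restricts trivially. A vertical divisor restricts to a translation invariant line bundle on a compact leaf. Hence any product of three vertical divisors is numerically trivial.
\end{enumerate}

The volume $h^n\cdot[A]=n!\,c_X$ of a fiber satisfies
\begin{equation}\label{eq:vol}
n!\,c_X=n\,m_jk_j\,(h^{n-1}\cdot Z_j).
\end{equation}
To see this, let $Z'$ be the preimage of $Z_j$ in the normalization of $X_j$. It meets each $\p^1$ in $e$ points and has degree $em_j$ over $Z_j$, where $e=2$ in type I and $e=1$ otherwise. The class $h-\frac{k_j}{e}Z'$ is pulled back from the abelian base, and $Z'^2$ is numerically trivial. Hence $h^n=n\frac{k_j}{e}h^{n-1}Z'$, which is \eqref{eq:vol}.

\subsection{Translations}
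For $v\in\Lambda$ let $t_v$ be the translation by $v$. We claim that it is an automorphism of $X_\ell$. It is an isomorphism in codimension one, since the canonical bundle is pulled back from $\ell$. It commutes with the local actions of $\BC^{n-1}$. So the loci where $t_v^{\pm1}$ is not a local isomorphism are finite unions of compact leaves, and they contain no rational curves. But the total image of a point of indeterminacy would contain a rational curve. This proves the claim.

By the theorem of the square, $t_{v+w}^*h-t_v^*h-t_w^*h+h$ is the class of a vertical divisor. It has degree zero on the characteristic curves, so by (i) it is a multiple of $f$. Hence $s\mapsto \deg s^*h$ is a quadratic function on $\sS$. Its quadratic part is the N\'eron--Tate height, which is positive definite on $\Lambda_\BR$. Completing the square gives
\begin{equation}\label{eq:mu}
\deg s^*h=\tfrac12|s-c|^2-\mu
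\end{equation}
for unique $c\in\sS_\BQ$ and $\mu\in\BQ$. This fixes our normalization of $|\cdot|^2$. The associated bilinear form is $(t_v^*h-h)\cdot([s+w]-[s])$. Up to sign, it is the cup product on $\sH$ defined by the polarization $h$.

\subsection{Proof of Proposition~\ref{prop:degree}}
It remains to compute $\mu$. Put $L=h+\mu f$. Since $h^{n+1}=0$ on $X$, on $X_\ell$ we have
\begin{equation}\label{eq:Ltop}
L^{n+1}=(n+1)\,\mu\,n!\,c_X.
\end{equation}

Choose $a>1$ with $a-1$ sufficiently divisible. Then $\nu(x)=ax-(a-1)c$ defines a rational self-map of $X_\ell$ of degree $a^{2n}$, and $\nu(s)-c=a(s-c)$. It is equivariant with respect to multiplication by $a$ on $\BC^{n-1}$. Hence it is resolved on a blow-up $\widetilde X$ as in Section~\ref{subsec:vertical}. Up to translation, it induces multiplication by $a$ on $\Sigma_j$.

On the generic fiber, $\nu^*L-a^2L$ lies in $\operatorname{Pic}^0\otimes\BQ$. By \eqref{eq:mu} its height is bounded on sections, so it vanishes. Therefore
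\[ \nu^*L=a^2L-E \]
on $\widetilde X$, where $E$ is a vertical $\BQ$-divisor of degree zero on all sections.

\begin{lemma}
The divisor $E$ can be chosen exceptional over $\bigcup_jZ_j$. The part of its trace over a singular point of $\Gamma_j$ has square $-(a^4-a^2)k_j^2\kappa_j$.
\end{lemma}
\begin{proof}
We drop the index $j$. We will find a divisor on $\widetilde\Sigma$, with bounded coefficients and the stated properties, which has degree $a^2h\cdot C-h\cdot\nu_*C$ on every compact curve $C$. As in (i), it agrees with the trace of $E$ up to a multiple of the fiber. Sections avoid $Z_j$, so these multiples sum to zero over all fibers, and the lemma follows.

\emph{Type I.} Multiplication by $a$ is resolved by the rays $(t,1)$ with $t\in\frac1a\BZ$. The class $h$ corresponds to the piecewise linear function $g$ which interpolates $kt^2/2$ at the integers. The required divisor is given by $a^2g(t)-g(at)$. This function is periodic and vanishes on $\BZ$. The square of its part over a node is minus the integral of its squared slope over $[0,1]$, that is
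\[ -\frac1a\sum_{i=0}^{a-1}a^4k^2\Big(\frac12-\frac{2i+1}{2a}\Big)^2=-\frac{(a^4-a^2)k^2}{12}. \]

\emph{Types II, III, IV.} Blow up the singular point with weights $(2,3)$, $(1,2)$, $(1,1)$ respectively. The exceptional curve $R$ has $R^2=-\kappa$. It has intersection number $1$ with each original component, so $h'=h-kR$ has degree zero on these components. Contracting them gives the quotient of the good reduction by a cyclic group of order $6$, $4$ or $3$. On this quotient $\nu$ is regular, and it has degree $a^2$ on $R$. Hence $\nu^*h'$ and $a^2h'$ have the same degree on all compact curves. The required divisor is $k(a^2R-\nu^*R)$.

It is exceptional, because $\nu$ preserves the smooth locus of the fibration. We have $(\nu^*R)^2=a^2R^2$. From
\[ a^2h'\cdot\nu^*R=\nu^*h'\cdot\nu^*R=a^2h'\cdot R \]
we get $R\cdot\nu^*R=R^2$. The square of the divisor is thus $k^2(a^4-a^2)R^2$.
\end{proof}

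We expand $a^{2n}L^{n+1}=(a^2L-E)^{n+1}$. The term linear in $E$ vanishes since $E$ is exceptional. The terms of order three and higher vanish by (ii). The lemma and \eqref{eq:vol} give
\[ L^{n+1}=\binom{n+1}{2}\sum_jk_j^2\kappa_j\,(h^{n-1}\cdot Z_j)=(n+1)\,n!\,c_X\sum_j\frac{k_j\kappa_j}{2m_j}. \]
Comparing with \eqref{eq:Ltop} and \eqref{eq:muj}, we find $\mu=\sum_j\mu_j$. \qed

\section{The contribution of a section}

\subsection{Overview}
A genus $0$ stable map to $X_\ell$ of degree one over $\ell$ has a unique horizontal component, which is a section. Let $M_{s,e}$ be the open and closed substack of maps whose horizontal component is $s$ and whose vertical part has degree $e$ against $h$. Its reduced virtual class has dimension zero.

\begin{prop}\label{prop:local}
For every $s\in\sS$,
\[ \sum_e\deg[M_{s,e}]^{\mathrm{red}}\,q^e=\prod_j\frac{q^{\mu_j}}{\eta_j}. \]
\end{prop}

\subsection{Reduction to a threefold}\label{subsec:threefold}
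Let $z_0,\dots,z_n$ be coordinates on $\p^n$ and let $\lambda$ be a coordinate on a small disc $\BD$. Reglue the open sets $\{z_i\neq0\}$ of $X$ by the Hamiltonian flows of $\lambda\,d\log(z_i/z_{i'})$. This gives the degenerate twistor family \cite{Mar,Ve2},
\[ \CX\to\p^n\times\BD. \]
Its Kodaira--Spencer class corresponds to $f$ under $\sigma$. Since $\beta_d\cdot f\neq0$, the family is transversal to the Hodge locus of $\beta_d$. Hence $X$ and $\CX$ have the same moduli space of stable maps in class $\beta_d$, and the reduced class of $X$ is the ordinary virtual class of $\CX$ \cite{MP,KT}. The same holds for $X_\ell\subset\CX_\ell$.

The foliation $\CF$ extends to $\CX_\ell$, and the family is trivial over small discs in $\ell$. Fix $s$ and a bound on $e$. Attach to $s$ the curves $\Gamma_j$ through it. In type I we keep only a sufficiently long finite chain centered at $s$. Call the resulting compact curve $\Gamma$. The domain of a map in $M_{s,e}$ is a tree, so the map lifts uniquely to $\Gamma$.

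Gluing the local leaf spaces of $\CX_\ell$ along $\Gamma$ gives a germ of a threefold $\CZ\to\ell\times\BD$. The projection to $\CZ$ is a submersion with relative tangent bundle $\CF$. The pullback of $\CF$ to any of our domain curves has no cohomology. So the projection identifies $M_{s,e}$, with its obstruction theory, with an open and closed substack of the stable maps to $\CZ$.

The normal bundle of $s$ in $\CZ$ is an extension of $\CO$ by $\omega_\ell$. Its class is $f\cdot s\neq0$. Thus $\CZ$ has the following properties.
\begin{enumerate}
\item[(a)] The section $s$ has normal bundle $\CO(-1)^{\oplus2}$.
\item[(b)] Near $\Gamma_j$ we have $\CZ=\Sigma_j\times\BD$.
\item[(c)] Among stable maps of degree one over $\ell$, those with image in $\Gamma$ form an open set.
\end{enumerate}
We prove the formula of Proposition~\ref{prop:local} for every germ with these properties. As in \cite{BKL}, we use that the virtual degree of a compact open substack is conserved when the germ is deformed.

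\subsection{Proof of Proposition~\ref{prop:local}}
Choose deformations $\Sigma_{j,\epsilon}$ over the discs in $\ell$ which contain no $(-2)$-curves for $\epsilon\neq0$. In type I the finite chain contracts to $xy=t^r$, and we take the simultaneous resolution of $xy=\prod_{i=1}^r(t-i\epsilon)$. The deformed surface has no compact curves. In the additive types we deform to an elliptic surface with $m_j+1$ irreducible nodal fibers.

These deformations are trivial near the circles in $s$ along which $\Sigma_j\times\BD$ is glued to the rest of $\CZ$. They define a deformation $\CZ_\epsilon$.

Any $(-2)$-curve $C\subset\Gamma_j$ can be flopped in the total space of the family $\Sigma_{j,\epsilon}$. The flop changes neither the central nor the general member of the family, and it changes the limit of a homology class by the reflection in $C$ \cite{BR}. Let $W$ be the group generated by these reflections.

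\begin{lemma}
The sections of $\CZ_\epsilon$ which converge to cycles supported on $\Gamma$ are in bijection with the orbit $W\cdot[s]$. Each has normal bundle $\CO(-1)^{\oplus 2}$.
\end{lemma}
\begin{proof}
By (a), the curve $s$ deforms uniquely after any sequence of flops. This gives a section with the stated normal bundle in each class of the orbit.

Conversely, take a family of sections, defined after a base change in $\epsilon$, with limit $\gamma=s+\alpha$. The cycle $\alpha$ is effective and vertical, and $\gamma$ is connected. Each section lies in a surface $\lambda=\text{const}$, whose canonical class has degree zero on it. Hence $\gamma^2=-2=s^2$ in the surface $\lambda=0$.

If $\gamma\cdot C<0$ for a vertical component $C$, flop $C$. This lowers the degree of $\alpha$. After finitely many flops, which depend only on the class, we have $\gamma\cdot C\geq0$ for all $C$. In
\[ 0=\gamma^2-s^2=\alpha\cdot\gamma+\alpha\cdot s \]
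both terms are now non-negative. So $\alpha\cdot s=0$, and by connectedness $\alpha=0$. The family is therefore the unique deformation of $s$ in the flopped family.
\end{proof}

The orbit is a product over $j$. With $Q=q^{k_j}$, the generating series of the degrees of its $j$-th factor is the following.

In type I we have the orbit of a minuscule weight of a root system of type $A$. Its elements correspond to the partitions that fit in a large box, and the number of added curves is the size of the partition. Within our degree bound the series is $\prod_i(1-Q^i)^{-1}$. If all fibers have type I, then $\CZ_\epsilon$ has no vertical curves and each section counts once. This proves the formula in that case.

In the additive types we have the orbit of the basic weight under the affine Weyl group of type $A_{m-1}$, where $m=m_j$. Its elements correspond to the $m$-cores. Their generating series is \cite{GKS}
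\[ \prod_{i\geq1}\frac{(1-Q^{mi})^m}{1-Q^i}. \]
Each section of $\CZ_\epsilon$ now meets $m+1$ nodal fibers of degree $mk_j$. After passing to the universal covers of the nodal fibers, the germ along this section satisfies (a), (b), (c), and all its fibers have type I. By the first case, the total factor for the $j$-th fiber is
\[ \prod_{i\geq1}\frac{(1-Q^{mi})^m}{1-Q^i}\cdot\frac{1}{(1-Q^{mi})^{m+1}}=\prod_{i\geq 1}\frac1{(1-Q^i)(1-Q^{mi})}=\frac{q^{\mu_j}}{\eta_j}. \]
This completes the proof. \qed

\section{Results}

\subsection{The theta series}
We evaluate \eqref{eq:Nm} by representing $f^n$ by the fiber $A$ over $o$. Let $M_d\subset\Mbar_{0,1}(X,\beta_d)$ be the preimage of $A$. It carries a reduced class of dimension $n-1$. Let $\p^{n-1}$ be the space of lines through $o$, with hyperplane class $H$. Taking the image line and the image of the marking defines
\[ \rho:M_d\to\p^{n-1}\times A. \]
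Since $A$ contains no rational curves, the marking lies on the horizontal component. Hence $\psi=\rho^*H$, and
\[ n!\,N_m(\beta_d)=\int_{\rho_*[M_d]^{\mathrm{red}}}H^{m-1}h^{n-m}. \]

Sections over a line through $o$ do not move, so the image of $\rho$ is finite over $\p^{n-1}$. Every component of the cycle $\rho_*[M_d]^{\mathrm{red}}$ therefore dominates $\p^{n-1}$, and we can compute its multiplicity over a general line $\ell$. The virtual class of $\CX$ restricts there to the virtual class of $\CX_\ell$, by base change along $\Mbar_{0,1}(\CX,\beta_d)\to\Mbar_{0,1}(\p^n,1)$. So the multiplicities are given by Proposition~\ref{prop:local}.

Identify $\sS$ with the set of sections over the geometric generic line. They are all defined over one finite Galois extension of the function field of $\p^{n-1}$. Let $Y\to\p^{n-1}$ be the normalization in this extension, with Galois group $\mathfrak G$. Evaluation at $o$ defines for every $s\in\sS$ a rational map
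\[ \varphi_s:Y\to A. \]
The closure of its graph is finite over the normal variety $Y$, so $\varphi_s$ is a morphism.

The map $\varphi_s^*:H^1(A,\BQ)\to H^1(Y,\BQ)$ is an affine linear function of $s$, and it extends to $\sS_\BQ$. The point $c$ is $\mathfrak G$-invariant, so its image takes values in $H^1(\p^{n-1},\BQ)=0$. Thus $\varphi_s^*=\varphi_v^*$ depends linearly on $v=s-c\in\Lambda_\BQ$. We extend $\varphi_v^*$ multiplicatively to $H^*(A,\BQ)$ and define
\[ p_k(v)=\frac1{|\mathfrak G|}\int_Y\varphi_v^*(h^k)\,H^{n-1-k},\qquad 0\leq k\leq n-1. \]
This polynomial is homogeneous of degree $2k$, and $p_0=1$. It is non-negative because $h|_A$ is ample. We have shown that
\[ n!\,\sN_m=\sum_{s\in\sS}p_{n-m}(s-c)\,q^{\deg s^*h}\prod_j\frac{q^{\mu_j}}{\eta_j}. \]
By Proposition~\ref{prop:degree} this is \eqref{eq:formula}.

\subsection{The Laplacian}
Let $e_i$ be an orthonormal basis of $\Lambda_\BR$, and let $\nabla^2=\sum_i\partial_{e_i}^2$.

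\begin{prop}\label{prop:laplace}
We have $\nabla^2p_k=2k(n-k+1)\,p_{k-1}$.
\end{prop}
\begin{proof}
Write $h|_A=\sum_{l=1}^nx_l\wedge y_l$. Let $h^{-1}$ be the symplectic form on $H^1(A,\BR)$ for which $x_l,y_l$ is a symplectic basis. We claim that for all $x,y\in H^1(A,\BR)$,
\begin{equation}\label{eq:parseval}
\sum_i\varphi_{e_i}^*(x)\cup\varphi_{e_i}^*(y)=h^{-1}(x,y)\,H\quad\text{in }H^2(Y,\BR).
\end{equation}
Granting this, the Leibniz rule gives $\nabla^2\varphi_v^*(\omega)=2H\,\varphi_v^*(h^{-1}\lrcorner\,\omega)$ for $\omega\in H^*(A,\BR)$. Contraction with $h^{-1}$ is the dual Lefschetz operator. It sends $h^k$ to $k(n-k+1)h^{k-1}$, and the proposition follows.

The left hand side of \eqref{eq:parseval} is $\mathfrak G$-invariant, hence a multiple of $H$. So it suffices to integrate over the preimage $C\subset Y$ of a general line in $\p^{n-1}$. Let $p:S\to C$ be the ruled surface of the lines parametrized by $C$. The point $o$ defines a section $B\subset S$ with $B^2=-|\mathfrak G|$.

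Let $S^\circ\subset S$ be the preimage of $U$. Let $\CV$ be the intersection complex on $S$ which restricts to $V$ on $S^\circ$, placed in degree $0$. We identify $V$ with its dual by $h$. By \eqref{eq:nofixed}, the cohomology of $\CV$ on a general fiber of $p$ is $\sH$, in degree $1$. By Lemma~\ref{lemma:rank} and the choice of $Y$, it has trivial monodromy. The decomposition theorem gives
\[ Rp_*\CV\cong\sH\otimes\BQ_C[-1]\ \oplus\ (\text{a complex with finite support}). \]

Hence every $v\in\sH$ extends to a class $\tilde v\in H^1(S,\CV)$. By \eqref{eq:nofixed}, a class in $H^1(S^\circ,V)$ is determined by its restriction to a general fiber. For $v\in\Lambda$ the class $\tilde v|_{S^\circ}$ is therefore the class of the section $v$, and so
\[ \tilde v|_B=\varphi_v^*\in H^1(C)\otimes H_1(A). \]
For $v\in T$ it is pulled back from $U$. Since $B$ maps to a point, $\tilde v|_B=0$ in this case.

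The decomposition also gives $H^2(S,\CV)=K+K'$. Here $K$ is spanned by the products $p^*\alpha\cup\tilde v$ with $\alpha\in H^1(C)$, and $K'$ is spanned by classes supported on fibers of $p$. The two subspaces are orthogonal, because $\alpha$ can be represented with support away from any finite set. On $K\cong H^1(C)\otimes\sH$ the intersection pairing is, up to sign, the product of the two cup products.

For $x\in H^1(A)$ consider the Gysin image $x[B]\in H^2(S,\CV)$. Its restriction to a fiber $\ell'$ of $p$ comes from $H^2_c(\ell'\cap U,V)$, which vanishes by \eqref{eq:nofixed}. Hence $x[B]$ is orthogonal to $K'$. It follows that $x[B]\cdot y[B]$ equals the pairing of the projections of these classes to $K$. The projections are determined by
\[ (p^*\alpha\cup\tilde v)\cdot x[B]=\pm\int_C\alpha\cup\varphi_v^*(x)\quad\text{for }v\in\Lambda, \]
and by the vanishing of the left hand side for $v\in T$. Expanding in the basis $e_i$, we obtain
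\[ |\mathfrak G|\,h^{-1}(x,y)=\pm\sum_i\int_C\varphi_{e_i}^*(x)\cup\varphi_{e_i}^*(y) \]
with a sign independent of $x$ and $y$. The sign is positive, since each $\varphi_{e_i}^*(h)$ has non-negative degree. This proves \eqref{eq:parseval}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:formula}}
For a homogeneous polynomial $p$ on $\Lambda_\BQ$ let
\[ \theta_p=\sum_{s\in\sS}p(s-c)\,q^{\frac12|s-c|^2}. \]
This is a quasi-modular form of weight $\frac12\operatorname{rank}\Lambda+\deg p$, and
\[ \frac{d}{dG_2}\theta_p=-\theta_{\nabla^2p}. \]
Indeed, $\theta_p$ is modular for harmonic $p$. Multiplication of $p$ by $\frac12|v|^2$ corresponds to $q\frac{d}{dq}$, and the commutator $[\frac d{dG_2},q\frac d{dq}]$ is $-2$ times the weight, see \cite{Za}.

By \eqref{eq:mon} the weight of $\eta_j$ is $\frac12\operatorname{rank}(\gamma_j-1)$. By \eqref{eq:formula} and Lemma~\ref{lemma:rank}, the series $\sN_m$ is quasi-modular of weight
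\[ \tfrac12(-4n-b_2+2)+2(n-m)=1-\tfrac{b_2}2-2m. \]
Proposition~\ref{prop:laplace} with $k=n-m$ gives \eqref{eq:HAE}. Since $p_0=1$, it also shows that no $p_k$ vanishes identically. The $p_k$ are non-negative and $\sS$ is non-empty, so $\sN_m$ is non-zero with non-negative coefficients. \qed

\subsection{Proof of Corollary~\ref{cor:growth}}\label{subsec:growth}
Put $w_j=1/k_j$ in type I and $w_j=1/k_j+1/(m_jk_j)$ otherwise. For $q=e^{-t}$ and $t\to0$, the theta series in \eqref{eq:formula} is bounded below by a positive constant and above by a power of $1/t$. The transformation law of $\eta$ gives
\[ \log\sN_1(e^{-t})\sim\frac{\pi^2}{6t}\sum_jw_j. \]
Since the coefficients are non-negative, the limit superior in the corollary equals $4\pi(\frac1{24}\sum_jw_j)^{1/2}$.

On $X_\ell$ we have $c_2(X)=c_2(T_{X_\ell}/\CF)$, and the rank two bundle $T_{X_\ell}/\CF$ has trivial determinant. The differential of $\pi$ is a section of $(T_{X_\ell}/\CF)^\vee\otimes\pi^*T_\ell$. It vanishes along $Z_j$ with multiplicity the Milnor number, which is $1$ in type I and $m_j+1$ otherwise. By \eqref{eq:vol},
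\[ \int_Xc_2(X)f^{n-1}h^{n-1}=(n-1)!\,c_X\sum_jw_j. \]
By \eqref{eq:rX} the left hand side is $24\,(n-1)!\,c_Xr_X$. Hence $\sum_jw_j=24\,r_X$. \qed

\subsection{Example: The two infinite series}\label{subsec:examples}
Let $(S,L)$ be a very general primitively polarized K3 surface with $L^2=2n-2$, or abelian surface with $L^2=2n+2$. Let $X_\chi$ be the moduli space of stable sheaves with Mukai vector $(0,L,\chi)$, or its Albanese fiber in the abelian case. It is fibered over $|L|=\p^n$. Let $\sN_m^\chi$ be the corresponding series, and put
\[ \vartheta=\sum_{v\in\BZ+\frac12}y^vq^{v^2/2},\qquad\Theta=\frac{\vartheta}{\eta^3},\qquad\mathsf A=\Big(y\frac d{dy}\Big)^2\log\vartheta. \]

\begin{prop}
We have
\[ \sum_{\chi\in\BZ}\sN_m^\chi(q)\,q^{\chi^2/(2L^2)}y^\chi=\frac{\mathsf A^{n-m}}{m!}\cdot
\begin{cases}\Theta^{2n-2}/\eta^{24}&\text{in $K3^{[n]}$-type,}\\[2pt] (n+1)^2\,\Theta^{2n+2}&\text{in Kummer type.}\end{cases} \]
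\end{prop}

For $m=1$ in $K3^{[n]}$-type this recovers Oberdieck's formula for uniruled divisors \cite{Ob1}, in the form given in \cite{OSY}.

\begin{proof}
The class $h$ restricts to the theta polarization on the fibers. A general pencil has $M=L^2$ base points. It has $6n+18$, respectively $6n+6$, nodal members, and these give fibers of type I with $k_j=1$.

The sections over the pencil are given by the divisors $\sum_i(v_i+\frac12)E_i$. Here the $E_i$ are the exceptional curves, $v\in(\BZ+\frac12)^M$ and $\sum_iv_i=\chi$. In the abelian case we must also twist by an element of $\operatorname{Pic}^0(S)$ to land in the Albanese fiber, and there are $(n+1)^2$ choices. The Galois group is transitive on the base points, so all coordinates of $c$ are equal. Hence
\[ |v-c|^2=\sum_iv_i^2-\frac{\chi^2}{M}. \]

The map $Y\to A$ defined by a single base point factors through a curve, up to isogeny. So $p_k$ has degree at most $2$ in each $v_i$. It is invariant under translation by $(1,\dots,1)$, and in \eqref{eq:formula} we may symmetrize it. Symmetric polynomials with these two properties are the highest weight vectors of the $\mathrm{SL}_2$-module $\operatorname{Sym}^M(\operatorname{Sym}^2\BC^2)$, which is multiplicity free. Hence we may replace $p_k$ by a multiple of
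\[ (v_1-v_2)^2\cdots(v_{2k-1}-v_{2k})^2. \]
The sum over all $v$ is then a multiple of $\vartheta^M\mathsf A^k$. Since $\mathsf A+2G_2$ is a Jacobi form, we have $\frac d{dG_2}\mathsf A=-2$. The constants are now fixed by $p_0=1$ and \eqref{eq:HAE}.
\end{proof}

\end{document}
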